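# Regularity and stability of spaces with bounded Ricci curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study non-collapsed RCD$(K,n)$ spaces whose scalar curvature, read off from the average volume of small balls, is bounded above. We show that, outside a closed set of codimension at least three, such a space is a $C^{1,\alpha}$ Riemannian manifold with bounded Ricci curvature. In the orientable case the codimension is at least four. We also show that the condition passes to non-collapsed Gromov–Hausdorff limits.

This yields a synthetic formulation of the Einstein equation which is stable and has a regularity theory. It rules out two-dimensional cone singularities and admits all Ricci-flat cones over closed Einstein manifolds of dimension at least two.

## 1. Introduction

The synthetic lower Ricci bounds of Lott–Villani [LV] and Sturm [St1] are useful for two reasons: they survive Gromov–Hausdorff limits, and they have strong geometric consequences. One would like a condition with the same two properties for two-sided bounds, and in particular for the Einstein equation.

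Several candidates exist. Gigli [G2] and Han [Ha] construct a measure-valued Ricci tensor, and Naber [Na] uses analysis on path space. Sturm [St2] uses the short-time behaviour of the heat flow or the concavity of the entropy; see also [ELS, Li]. The Ricci tensor, the path space condition and the entropic condition do not detect the tip of a two-dimensional cone. The heat flow condition does, and Erbar and Sturm [ES] proved that it tolerates no cone other than Euclidean space. Hence it cannot be stable, since the Eguchi–Hanson metric blows down to $\mathbb R^4/\pm$. A further variant in [St2] is stable along sequences with a common modulus in its defining inequality.

Non-collapsed limits of manifolds with bounded Ricci curvature have cone singularities, but none of codimension two [CN]. A condition describing them must tell the two kinds apart. We show that volume does so.

Throughout, $n\ge2$ and $(X,d,m)$ is a *non-collapsed* RCD$(K,n)$ space, meaning that $m=\mathcal H^n$. Put
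$$s_r(x):=\frac{6(n+2)}{r^2}\Big(1-\frac{m(B_r(x))}{\omega_nr^n}\Big).$$
We say that $\mathrm{scal}\le\Lambda$ on an open set $O\subset X$ if there is a sequence $r_j\to0$ with
$$\limsup_{j\to\infty}\int\phi\,s_{r_j}\,dm\le\Lambda\int\phi\,dm\qquad\text{for all }0\le\phi\in C_c(O).\tag{1.1}$$
No rate of convergence is required. On a manifold with $\mathrm{Ric}\ge K$, an upper bound on the scalar curvature amounts to an upper Ricci bound.

Let $X_{\rm reg}$ be the set of points with Euclidean tangent cone and $X_{\rm sing}$ its complement. Our first main result describes the spaces that satisfy (1.1).

**Theorem 1.1.** *For a non-collapsed RCD$(K,n)$ space $X$ and $\Lambda\in\mathbb R$ the following are equivalent:*

1. *$\mathrm{scal}\le\Lambda$ on $X$.*
2. *Outside a closed $\mathcal H^{n-2}$-null set, $X$ is locally isometric to a Riemannian manifold without boundary whose metric $g$ lies in $W^{2,p}_{\rm loc}$ for all $p<\infty$ and satisfies $\mathrm{scal}_g\le\Lambda$ a.e.*

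*In this case:*

- *(a) The set in 2 can be taken to be $X_{\rm sing}$. Its Hausdorff dimension is at most $n-3$, and at most $n-4$ if $X_{\rm reg}$ is orientable. A negative bound means that the set is empty.*
- *(b) $K\le\mathrm{Ric}_g\le\Lambda-(n-1)K$ a.e.*
- *(c) $s_r\to\mathrm{scal}_g$ in $L^1_{\rm loc}(X)$ as $r\to0$.*

Although (1.1) concerns only the limit $r\to0$, it is a closed condition.

**Theorem 1.2.** *Let $(X_i,p_i)$ be non-collapsed RCD$(K,n)$ spaces with $\mathrm{scal}\le\Lambda$ and $m(B_1(p_i))\ge v>0$. Then every pointed Gromov–Hausdorff limit $X$ satisfies $\mathrm{scal}\le\Lambda$, so this class is compact. On $X_{\rm reg}$ the metrics converge in $C^{1,\alpha}_{\rm loc}$ and weakly in $W^{2,p}_{\rm loc}$. In particular any additional bound $\mathrm{Ric}_g\le K'$ is preserved.*

Call $X$ *Einstein* with constant $K$ if it is a non-collapsed RCD$(K,n)$ space with $\mathrm{scal}\le nK$. Let $v_K(r)$ be the volume of an $r$-ball in the simply connected space form with $\mathrm{Ric}=K$.

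**Corollary 1.3.** *For a compact non-collapsed RCD$(K,n)$ space the following are equivalent:*

1. *$X$ is Einstein with constant $K$.*
2. *$\displaystyle\liminf_{r\to0}\,r^{-n-2}\int_X\big(v_K(r)-m(B_r(x))\big)\,dm(x)=0$.*
3. *Outside a closed set of codimension at least three, $X$ is a real analytic Riemannian manifold with $\mathrm{Ric}=Kg$.*

In [ES] the sphere is characterized by the distribution of the distance between two random points. By Corollary 1.3, the expansion of that distribution at zero characterizes Einstein spaces. The counterpart of the cone theorem of [ES] is the following.

**Corollary 1.4.** *Let $n\ge3$ and let $Z$ be a non-collapsed RCD$(n-2,n-1)$ space. The Euclidean cone over $Z$ satisfies $\mathrm{scal}\le\Lambda$ for some $\Lambda$ if and only if $Z$ is Einstein with constant $n-2$.*

The use of volume to define scalar curvature is not new. Up to a constant, weak limits of $s_rm$ are the mm-curvature of Kapovitch–Lytchak–Petrunin [KLP]. Flaim–Hupp–Sturm [FHS] propose to define Ricci-flatness by nonnegative Ricci curvature and nonpositive total scalar curvature, the latter given by Gaussian volume asymptotics. To our knowledge, neither regularity nor stability was known for such conditions.

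For limits of smooth manifolds with bounded Ricci curvature, the structure in Theorem 1.1 is due to Anderson, Cheeger–Colding and Cheeger–Naber [An, CC, CN]. Tian–Wang [TW] treat almost Einstein manifolds by Ricci flow. All of these proofs use the smoothness of the approximating manifolds. In the synthetic setting, Honda–Zhang [HZ] obtain $W^{1,p}$ metrics from a positive injectivity radius, an assumption that excludes all singular points.

Our main step is an $\varepsilon$-regularity theorem (Theorem 3.1). It cannot follow from Bochner's formula alone: on a two-dimensional cone that formula holds with $\mathrm{Ric}=0$, and the curvature is hidden in the degeneration of harmonic coordinates. We show that such hidden curvature would have to concentrate, at some place and scale, along an $(n-2)$-plane. There we apply a weak Gauss–Bonnet formula on the transversal surfaces, which connects that scale directly with the limit in (1.1).

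Gauss–Bonnet on level sets has been used on smooth manifolds by Stern [Ste] and Lebedeva–Petrunin [LP]. Our treatment of concentration is modelled on the defect measures of Ambrosio–Soner [AS] and Lin [Lin]. Once Theorem 3.1 is available, cones of arbitrary angle are excluded by adapting the slicing argument of [CN].

**Organization.** Section 2 collects the calculus we need and the properties of harmonic charts. Section 3 proves $\varepsilon$-regularity. Section 4 treats cones of codimension two and derives the results above.

## 2. Preliminaries

Unless stated otherwise, $c,C>0$ depend only on $n$. The symbol $\Psi$ denotes a quantity depending on $n$ and $\varepsilon$ that tends to $0$ with $\varepsilon$. We write $(f)_B$ for the mean of $f$ over $B$.

### 2.1. Synthetic lower Ricci bounds

We use the following facts from [DG].

- The Bishop and Bishop–Gromov inequalities hold.
- Pointed spaces with $m(B_1)\ge v$ form a compact class, on which the volume of balls is continuous. Balls of almost Euclidean volume are almost Euclidean on smaller scales.
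- Tangent cones are metric cones, and $m(X_{\rm sing})=0$.
- The set of points at which no tangent cone splits off $\mathbb R^{l+1}$ has dimension at most $l$.

We also use the local Poincaré and Sobolev inequalities, Laplace comparison and the splitting theorem [G1], and cut-off functions with bounded Laplacian [MN]. Functions with constant Laplacian satisfy interior gradient estimates [Ji]. Along convergent sequences of spaces, Rellich's theorem holds, bounded harmonic functions subconverge strongly in $W^{1,2}_{\rm loc}$, and harmonic functions on the limit can be locally approximated by harmonic ones [AH].

If $w$ has constant Laplacian, then $|\nabla w|^2\in W^{1,2}_{\rm loc}$ and
$$\tfrac12\mathbf\Delta|\nabla w|^2=|\nabla^2w|^2m+\mathbf{Ric}(\nabla w,\nabla w),\qquad \mathbf{Ric}(\nabla w,\nabla w)\ge K|\nabla w|^2m,\qquad \operatorname{tr}\nabla^2w=\Delta w,$$
see [Sa, G2, Ha]. These measures vanish on sets of zero capacity. Sobolev functions are always taken quasi-continuous.

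### 2.2. Upper bounds

For $\kappa>0$, let $\mathcal C(\kappa)$ be the class of non-collapsed RCD$(-\kappa,n)$ spaces with $\mathrm{scal}\le\kappa$ outside some closed $\mathcal H^{n-2}$-null set. Dividing the distance by $r$ takes $\mathcal C(\kappa)$ to $\mathcal C(\kappa r^2)$. By Bishop's inequality, $s_r+C\kappa\ge\kappa$ when $\kappa r^2\le1$.

By the next lemma, either condition in Theorem 1.1 implies $X\in\mathcal C(\kappa)$ for $\kappa>|K|+|\Lambda|$.

**Lemma 2.1.** *Let $g$ be a uniformly elliptic $W^{2,4n}$ metric on a Euclidean ball. Then $s_r\to\mathrm{scal}_g$ a.e., and $\sup_{r\le r_0}|s_r|$ is integrable on smaller balls. The radius $r_0$ and the integral are controlled by the ellipticity and the $W^{2,4n}$ norm.*

*Proof.* By Morrey's inequality, $g$ differs on $B_r(x)$ from its first Taylor polynomial by at most $Cr^2(|\partial^2g|^{2n})_{B_r(x)}^{1/2n}$. At a.e. $x$ it differs from its second Taylor polynomial by $o(r^2)$. Apply the classical volume expansion to these smooth metrics, and then the maximal function theorem. ∎

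On $X\in\mathcal C(\kappa)$, a harmonic map $u=(u^a)$ has Gram matrix $M^{ab}=\langle\nabla u^a,\nabla u^b\rangle$. We set
$$\Gamma^{ab}:=\tfrac12\mathbf\Delta M^{ab}+\kappa M^{ab}m,\qquad\Gamma_u:=\sum_a\Gamma^{aa}.$$
The matrix of measures $\Gamma^{ab}$ is positive semidefinite, and $\Gamma_u\ge|\nabla^2u|^2m$. For manifolds, the following estimate goes back to [CN].

**Lemma 2.2.** *Let $\kappa\le1$ and let $u:B_6\to\mathbb R^l$ be harmonic, with $|\nabla u|\le C$ and $|(M)_{B_6}-I|\le\frac12$. Let $J=\sqrt{\det M}$, and let $P$ be the orthogonal projection onto $\ker du$ where $J>0$. Then*
$$|\mathbf\Delta J|(B_5)+\int_{B_5}J|\nabla P|^2\,dm\le C\big(\Gamma_u(B_6)+\kappa\big).$$

*Proof.* Put $\omega=du^1\wedge\dots\wedge du^l$. Where $J>0$ we have $|\nabla\omega|^2=|\nabla J|^2+\frac12J^2|\nabla P|^2$. In particular
$$J|\nabla P|\le C|\nabla^2u|.\tag{2.1}$$
By the chain rule, $\frac12\mathbf\Delta J^2$ is the sum of two terms. The first is $\sum(\operatorname{cof}M)_{ab}\mathbf{Ric}(\nabla u^a,\nabla u^b)\ge-l\kappa J^2m$. The second is the same algebraic expression in $\nabla u,\nabla^2u$ as in Euclidean space, namely $|\nabla\omega|^2+O(J|\nabla^2u|^2)$. Computing $\mathbf\Delta\sqrt{J^2+\tau}$ and letting $\tau\to0$ gives
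$$\mathbf\Delta J\ge\big(\tfrac12J|\nabla P|^2-C|\nabla^2u|^2-C\kappa\big)m.$$
It remains to bound $\int J\Delta\phi$ for a cut-off function $\phi$. Now $J$ is an affine function of $M$ up to an error $O(|M-(M)_{B_6}|^2)$. The affine part is controlled by the definition of $\Gamma^{ab}$, and the error by the Poincaré inequality. ∎

### 2.3. A weak curvature tensor

We need a version of the distributional curvature of [G3]. On a ball, call a tensor field *admissible* if it is a finite sum of terms $f\,\nabla w_1\otimes\dots\otimes\nabla w_l$, where $f\in W^{1,2}\cap L^\infty$ and the $w_i$ are harmonic on a larger ball. Such fields have covariant derivatives in $L^2$, which are local and obey the Leibniz rules [G2]. We write $A\wedge B=A\otimes B-B\otimes A$.

For a compactly supported admissible bivector field $\Omega$ we have
$$\int\nabla_i\Omega^{ij}\,\nabla_jf\,dm=0\qquad(f\in W^{1,2}).\tag{2.2}$$
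For test functions this is the symmetry of the Hessian, and the general case follows by density.

Let $A,B$ be admissible vector fields, and let $Z$ be a compactly supported admissible $3$-tensor, skew in its first two indices. Define
$$\mathsf R(Z,A):=-\int\nabla_iZ^{ijk}\,\nabla_jA_k\,dm,\qquad\mathrm{Ric}[A,B]:=\int\big(\operatorname{div}A\operatorname{div}B-\nabla^kA^j\,\nabla_jB_k\big)dm,$$
where in the second formula one of the two fields has compact support.

Applying (2.2) to $f=\langle A,B\rangle$ gives $\mathsf R(\Omega\otimes B,A)=-\mathsf R(\Omega\otimes A,B)$. Hence $\mathsf R(fZ,A)=\mathsf R(Z,fA)$ for admissible functions $f$.

Applying (2.2) to $\Omega=A\wedge B$ gives $\mathrm{Ric}[fA,B]=\mathrm{Ric}[A,fB]$. For harmonic $w,w'$ and compactly supported admissible $f$ we then have
$$\mathrm{Ric}[f\nabla w,\nabla w']=\int f\,d\mathbf{Ric}(\nabla w,\nabla w').\tag{2.3}$$
For $w=w'$ this is Bochner's formula, and the general case follows by polarization.

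Now suppose that admissible fields $E_1,\dots,E_n$ are orthonormal on a Borel set $G$. Expanding in this frame and using locality, we obtain two facts.

- If the tensors $Z_s$ vanish outside $G$, then $\sum_s\mathsf R(Z_s,A_s)$ depends only on $\sum_sZ_s\wedge A_s\in\Lambda^2\otimes\Lambda^2$. Here the wedge acts on the last index of $Z_s$.
- If $A$ has compact support and vanishes outside $G$, then
$$\sum_b\mathsf R\big((E_b\wedge A)\otimes E_b,B\big)=\mathrm{Ric}[A,B].\tag{2.4}$$

### 2.4. Harmonic charts

Let $X\in\mathcal C(\kappa)$. A ball $B_r(p)$ is *$\varepsilon$-flat* if $\kappa r^2\le\varepsilon$ and $m(B_r(p))\ge(1-\varepsilon)\omega_nr^n$. An *$\varepsilon$-chart at $(p,r)$* is a harmonic map $U:B_{10r}(p)\to\mathbb R^n$ such that $B_{r/\varepsilon}(p)$ is $\varepsilon$-flat and
$$(M)_{B_r(p)}=I,\qquad(|M-I|)_{B_{10r}(p)}\le\varepsilon.$$
We always take $\varepsilon$ small depending on $n$. Usually we normalize $r=1$, $U(p)=0$ and write $B_s=B_s(p)$. Then $|\nabla U|\le C$ on $B_9$ and $\Gamma_U(B_9)\le\Psi$. As $\varepsilon\to0$, the space converges to $\mathbb R^n$ and $U$ to an isometry.

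We recall the transformation and canonical Reifenberg theorems of [CJN]; see [BNS, HP] for RCD spaces. They state that $U$ maps $B_5$ homeomorphically onto an open set, and that for $x\in B_5$ and $r\le\frac1{10}$ there is a unique lower triangular matrix $T_{x,r}$ with positive diagonal such that
$$U_{x,r}:=T_{x,r}U\quad\text{is a $\Psi$-chart at }(x,r).$$
Comparing consecutive dyadic scales and using $|\nabla U|\le C$, we get
$$|T_{x,r}|\le Cr^{-\Psi},\qquad|T_{x,r}^{-1}|\le C,\qquad\Gamma_U(B_{9r}(x))\le Cr^{n-2}.\tag{2.5}$$

**Lemma 2.3.** *Let $U$ be an $\varepsilon$-chart at $(p,1)$.*

1. *If $w$ is harmonic on $B_6$ with $|\nabla w|\le1$, then $\nabla w=\sum\ell_a\nabla U^a$ a.e. on $B_5$, for functions $|\ell_a|\le C$.*
2. *The matrix $M$ is invertible a.e. on $B_4$, and*
$$\int_{B_4\cap\{|M-I|>1/4\}}|M^{-1}|^2\,dm\le C\int_{B_5}|M-I|^2\,dm.$$

*Proof.* 1. There is $\theta=\theta(n)$ with the following property. If $w$ is harmonic on $B_r(x)$ with $|\nabla w|\le1$, then $|\nabla(w-\xi\cdot U_{x,r})|\le\theta^{1/2}$ on $B_{\theta r}(x)$ for some $|\xi|\le C$. This follows by compactness from Taylor's formula in $\mathbb R^n$ and the gradient estimate.

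Iterate this property. By (2.5) the coefficients converge to a vector $\ell(x)$ with $|\ell(x)|\le C$, and $|\nabla(w-\ell(x)\cdot U)|\le Cr^{1/4}$ on $B_r(x)$. This gives the claim at Lebesgue points of the Gram matrix of $(w,U)$.

2. Consider the balls $B=B_r(x)$ with $r\le\frac1{10}$ and $B_{2r}(x)\subset B_5$. Let $M_B$ be the Gram matrix of $U_{x,r}$, and put
$$a(t):=\sup_B\frac{m\big(B\cap\{|M_B^{-1}|>t\}\big)}{m(B)},$$
where $|M_B^{-1}|=\infty$ if $M_B$ is singular.

For a.e. $y\in B$ with $|M_B(y)-I|>\frac14$, there is a largest $s\le r$ with $(|M_B-I|^2)_{B_s(y)}\ge\frac1{16}$, and it satisfies $s\le\Psi r$. By Vitali's lemma these points are covered by balls $B'=B_{5s}(y)$ with
$$\sum m(B')\le C\int_{B_{2r}(x)}|M_B-I|^2\le\Psi\,m(B).$$
By maximality $|(M_B)_{B'}-I|\le\frac14$, so $|M_B^{-1}|\le C|M_{B'}^{-1}|$ on $B'$. Hence $a(Ct)\le\Psi a(t)$ for $t\ge1$, and therefore $a(t)\le Ct^{-3}$.

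Thus $(|M_{B}^{-1}|^2)_{B}\le C$ for all these balls. The same covering, applied to $M$ on $B_4$, gives the claim. ∎

The next lemma is where volume enters. It is a form of the sharp splitting principle of [CJN]; the point is that the bound is linear in the volume deficit.

**Lemma 2.4.** *If $B_{r/\varepsilon}(x)$ is $\varepsilon$-flat, there is a $\Psi$-chart $V$ at $(x,r)$ with*
$$\Gamma_V(B_{10r}(x))\le C\int_{B_{2r}(x)}(s_{100r}+C\kappa)\,dm.$$

*Proof.* Let $r=1$, $R=100$ and $y\in B_2(x)$. Put $\varrho=d(y,\cdot)^2/2$, $D=s_R(y)+C\kappa$ and $v(t)=m(B_t(y))$. By Laplace comparison, $\sigma:=(n+C\kappa)m-\mathbf\Delta\varrho\ge0$ on $B_R(y)$. Bishop's inequality gives
$$\int(R^2/2-\varrho)_+\,d\sigma=(n+2+C\kappa)\int_0^Rt\,v(t)\,dt-R^2v(R)\le CD.$$

Solve $\Delta b=n$ on $B_{50}(y)$ with $w=b-\varrho\in W_0^{1,2}$. Then $|w|\le C$, and $\mathbf\Delta w$ has total variation at most $CD$. Testing with truncations of $w$ gives $\int_{\{|w|\le t\}}|\nabla w|^2\le CtD$. The Sobolev inequality then gives $m\{|w|>t\}\le C(D/t)^q$ for some $q>1$. Summing over dyadic $t\ge D$, we find
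$$\int\big(|w|+|\nabla w|+|\nabla w|^2\big)dm\le CD,\qquad\text{hence}\qquad\int\big||\nabla b|^2-2b\big|\,dm\le CD.$$

On functions with constant Laplacian, the quadratic form
$$\Gamma^\circ(f)=\tfrac12\mathbf\Delta|\nabla f|^2+\big(\kappa|\nabla f|^2-\tfrac1n(\Delta f)^2\big)m$$
is nonnegative. We have $\Gamma^\circ(b)=\frac12\mathbf\Delta(|\nabla b|^2-2b)+\kappa|\nabla b|^2m$, so testing with a cut-off function gives $\Gamma^\circ(b)(B_{20}(y))\le CD$.

Choose $y_0,\dots,y_n$ within distance $1/(10n)$ of points corresponding to $0$ and the standard basis of $\mathbb R^n$, such that $D(y_a)\le C\int_{B_2(x)}D$. The functions $b_0-b_a$ are harmonic, and $\Gamma_{b_0-b_a}\le2\Gamma^\circ(b_0)+2\Gamma^\circ(b_a)$. As $\varepsilon\to0$ they converge to uniformly independent affine functions. A bounded linear transformation turns them into the required chart. ∎

**Lemma 2.5.** *For an $\varepsilon$-chart $U$ at $(p,1)$ we have $|\mathbf{Ric}(\nabla U^a,\nabla U^b)|\le C\kappa\,m$ on $B_4\cap\{\det M>0\}$.*

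*Proof.* Let $V$ be the chart of Lemma 2.4 at $(x,r)$, with Gram matrix $N$. By Lemma 2.3, $\nabla U=L\nabla V$ on $B_{5r}(x)$ with $|L|\le C$. So $\det M\le C\det N$.

By Cramer's rule, $\det N\,\nabla U^a=\sum_bf^a_b\nabla V^b$ with admissible functions $|f^a_b|\le C\det N$. From (2.3) we get
$$(\det N)^2\,\mathbf{Ric}(\nabla U^a,\nabla U^a)=\sum_{b,c}f^a_bf^a_c\,\mathbf{Ric}(\nabla V^b,\nabla V^c).$$
Hence the nonnegative measure $\mathbf{Ric}(\nabla U^a,\nabla U^a)+\kappa M^{aa}m$ is at most $C\Gamma_V$ on $B_{5r}(x)\cap\{\det M>0\}$.

Let $B$ be a small ball whose double avoids the exceptional set in the definition of $\mathcal C(\kappa)$. Cover $B$ by balls of radius $r=r_j/100$ with bounded overlap. By Lemma 2.4 and (1.1), the measure of $B\cap\{\det M>0\}$ is at most $C\kappa\,m(B)$. The exceptional set carries no mass, by (2.5). The off-diagonal entries are bounded by the Cauchy–Schwarz inequality. ∎

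## 3. Regularity of almost Euclidean balls

This section proves the following synthetic form of Anderson's theorem.

**Theorem 3.1.** *There are $\varepsilon_0,c>0$, depending only on $n$, with the following property. Let $X\in\mathcal C(\kappa)$ and let $B_r(p)$ be $\varepsilon_0$-flat. Then $B_{cr}(p)$ has harmonic coordinates in which the distance is locally induced by a Riemannian metric $g$. After scaling to $r=1$,*
$$\tfrac12I\le g\le2I,\qquad\|g\|_{W^{2,q}}\le C(n,q)\ \text{ for all }q<\infty,\qquad|\mathrm{Ric}_g|\le C\kappa.$$

In what follows, $U$ is an $\varepsilon$-chart at $(p,1)$, and
$$k=M-I,\qquad\partial_c=\langle\nabla U^c,\nabla\,\cdot\,\rangle,\qquad H_{abc}=\nabla^2U^a(\nabla U^b,\nabla U^c).$$
We identify $\varphi\in C_c^\infty(B_4^{\mathbb R^n})$ and its partial derivatives $\varphi_a,\varphi_{ab},\dots$ with their compositions with $U$. Then
$$2H_{abc}=\partial_ck^{ab}+\partial_bk^{ac}-\partial_ak^{bc},\qquad\sum_bH_{abb}=\sum_{b,c}H_{abc}k^{bc}+O(|k|^2|\nabla^2U|),\tag{3.1}$$
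$$\int\varphi\,\partial_ck^{ab}\,dm=-\int\Big(\varphi_c+\sum_d\varphi_dk^{dc}\Big)k^{ab}\,dm,\qquad\Delta\varphi=\sum_{c,d}M^{cd}\varphi_{cd}.\tag{3.2}$$
For the second identity in (3.1), put $S=\sum\nabla U^b\otimes\nabla U^b$ and pair the trace-free tensor $\nabla^2U^a$ with $S-I=(S^2-S)-(S-I)^2$. The identities (3.2) hold because $U$ is harmonic.

The key estimate says that $n-2$ coordinates control the remaining two.

**Proposition 3.2.** *Let $u=(U^1,\dots,U^{n-2})$ and $\|k\|=\|k\|_{L^2(B_6)}$. Then*
$$\Gamma_U(B_1)\le C\Big(\Gamma_u(B_6)+\kappa+\|k\|^2+\|k\|\,\Gamma_U(B_6)^{1/2}\Big).$$

*Proof.* **Step 1: a vector field.** Let $J$ and $P$ be associated with $u$ as in Lemma 2.2; for $n=2$, take $J=1$ and $P=I$. Let $e_1,\dots,e_n$ be the Gram–Schmidt frame of $\nabla U^1,\dots,\nabla U^n$, and put
$$\Sigma=J\,e_{n-1}\wedge e_n,\qquad\vartheta_j=\langle\nabla_je_n,e_{n-1}\rangle.$$
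Derivatives of the frame are defined a.e. by the chain rule. The form $\vartheta$ is the connection form of the level surfaces of $u$. Up to sign, $\Sigma$ is the Hodge dual of $du^1\wedge\dots\wedge du^{n-2}$. So the symmetry of Hessians gives $\nabla_i\Sigma^{ij}=0$ a.e.

We also need tensors $Y_1,\dots,Y_{n-2}$, which will account for the curvature normal to the level surfaces. At a given point, rotate the target of $u$ so that $\nabla u^a=\sigma_a\epsilon_a$, with orthonormal $\epsilon_a$ and $\sigma_1\le\sigma_2\le\cdots$. Set
$$Y_a=\sum_{b\le n-2}\frac{J\sigma_a}{\sigma_a^2+\sigma_b^2}\,(\epsilon_b\wedge\epsilon_a)\otimes\epsilon_b.$$
For $n\le3$ these tensors vanish. We have
$$\sum_aY_a\wedge\nabla u^a=J\sum_{a<b\le n-2}(e_a\wedge e_b)^{\otimes2},\qquad|Y|\le C,\qquad|\nabla Y|\le C|\nabla^2u|.\tag{3.3}$$

The last bound must be uniform as $du$ degenerates, so we give the argument. Invariantly, $Y=J\iota(\iota^*\iota)^{-1}$, where $\iota$ maps $\Omega\in\Lambda^2(\ker du)^\perp$ to $(\Omega\nabla u^a)_a$. Thus $Y$ is a smooth equivariant function of the full-rank matrix $du$. The singular values of $\iota$ are at least $\sigma_2$, and $J\le C\sigma_1\sigma_2$. Hence $|Y|\le C\sigma_1$.

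A unit variation of $du$ is the sum of a variation preserving $\ker du$ and an infinitesimal rotation of size at most $C/\sigma_1$. The first changes $J$ by at most $C\sigma_2$ and $\iota(\iota^*\iota)^{-1}$ by at most $C\sigma_2^{-2}$. The second changes $Y$ by at most $C|Y|/\sigma_1$. In both cases the variation of $Y$ is bounded, which proves (3.3).

Define
$$W^i=\Sigma^{ij}\vartheta_j-\sum_aY_a^{ijl}\,\nabla_j\nabla_lu^a,\qquad\mathcal G(\psi)=-\int\langle\nabla\psi,W\rangle\,dm.$$
Since $e_{n-1}=P\nabla U^{n-1}/|P\nabla U^{n-1}|$, inequality (2.1) gives
$$|W|\le C|M^{-1}|^{1/2}|\nabla^2U|.\tag{3.4}$$
By Lemma 2.3, $W\in L^1(B_4)$. We shall estimate $\mathcal G$ first at small scales and then at scale one.

**Step 2: a local estimate.** Put $\nu=(|\nabla^2u|^2+J|\nabla P|^2)m$. Let $x\in\bar B_3$, let $r$ be small, and let $V$ be the chart of Lemma 2.4 at $(x,r)$, with Gram matrix $N$. We claim that
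$$|\mathcal G(\psi)|\le C\,(\nu+\Gamma_V+\kappa m)(B_{5r}(x))\tag{3.5}$$
for every Lipschitz function $\psi$ supported in $B_{4r}(x)$ with $|\psi|+r|\nabla\psi|\le1$.

We first change the frame. The chart $\tilde U=U_{x,r}$ has the same Gram–Schmidt frame as $U$. After an orthogonal transformation of $V$, we have $|\nabla(V-\tilde U)|\le\Psi$ on $B_{6r}(x)$. Lemma 2.3 gives $\nabla V=(I+A)\nabla\tilde U$ on $B_{5r}(x)$, with $|A|\le\Psi$.

Let $f,f'$ be the orthonormalization of $P\nabla V^{n-1},P\nabla V^n$. Since $A$ is small, $f\wedge f'=e_{n-1}\wedge e_n$ and $f\ne-e_{n-1}$. Hence the angle $\alpha\in(-\pi,\pi)$ from $e_{n-1}$ to $f$ is a smooth function of the Gram matrix of $(U,V)$. The new connection form is $\vartheta'=\langle\nabla f',f\rangle=\vartheta-d\alpha$.

Define $W'$ like $W$, with $\vartheta'$ in place of $\vartheta$. We have $|P\nabla V^{n-1}|\ge c|N^{-1}|^{-1/2}$, so (2.1) gives
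$$|W'|\le C|N^{-1}|^{1/2}\big(|\nabla^2u|+|\nabla^2V|\big).\tag{3.6}$$

Let $\zeta_\tau=\zeta(\tau\operatorname{tr}M^{-1})$, where $\zeta$ is a cut-off function equal to $1$ near $0$. Then $\zeta_\tau\alpha\Sigma$ is admissible, and $\nabla\zeta_\tau\to0$ in $L^1$ as $\tau\to0$, by Lemma 2.3. Thus (2.2) gives $\int\Sigma^{ij}\nabla_i\psi\nabla_j\alpha\,dm=0$. We may therefore compute $\mathcal G(\psi)$ with $W'$.

Let $\chi$ be a smooth function of $N$ that equals $1$ where $|N-I|\le\frac14$ and vanishes outside $G=\{|N-I|\le\frac12\}$. Then
$$\mathcal G(\psi)=-\int\langle\nabla(\chi\psi),W'\rangle+\int\psi\langle\nabla\chi,W'\rangle-\int(1-\chi)\langle\nabla\psi,W'\rangle.$$
The second term obeys (3.5), because $|\nabla\chi|\le C|\nabla^2V|\mathbf 1_G$. So does the third, by (3.6), the Cauchy–Schwarz inequality and
$$r^{-2}\int_{B_{4r}(x)\cap\{|N-I|>1/4\}}|N^{-1}|\le Cr^{-2}\int_{B_{5r}(x)}|N-I|^2\le C\,\Gamma_V(B_{5r}(x)).$$

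For the first term, note that on $G$ the tensors $\Sigma,Y_a$ and the frame $(E_a)=(e_1,\dots,e_{n-2},f,f')$ agree with admissible fields. Only the components normal to $\ker du$ contribute to $\langle\nabla_if,\nabla_jf'\rangle$, so this product is $O(|\nabla P|^2)$. Together with $\nabla_i\Sigma^{ij}=0$ and (3.3), this gives
$$-\int\langle\nabla(\chi\psi),W'\rangle=\mathsf R(\chi\psi\,\Sigma\otimes f,f')-\sum_a\mathsf R(\chi\psi\,Y_a,\nabla u^a)+O\big(\nu(B_{5r}(x))\big).$$

Put $\eta_a=-1$ for $a\le n-2$ and $\eta_{n-1}=\eta_n=1$. Then
$$(f\wedge f')^{\otimes2}-\sum_{a<b\le n-2}(e_a\wedge e_b)^{\otimes2}=\frac12\sum_{a,b}\eta_a(E_b\wedge E_a)^{\otimes2}.$$
By (3.3) and (2.4), the two curvature terms therefore combine to $\frac12\sum_a\eta_a\mathrm{Ric}[\chi\psi JE_a,E_a]$. On $G$ the $E_a$ are bounded combinations of the $\nabla V^b$. By (2.3) this sum is at most $C(\Gamma_V+\kappa m)(B_{5r}(x))$ in absolute value. This proves (3.5).

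**Step 3: summation.** Fix a smooth function $0\le\varphi\le1$ of $U$ that equals $1$ on $B_1$ and is supported in $B_3$. We claim that
$$|\mathcal G(\varphi)|\le C\big(\Gamma_u(B_6)+\kappa\big).\tag{3.7}$$

The right-hand side of (3.5) is always at most $Cr^{n-2}$. This follows from (2.5) and from Lemma 2.2, applied at scale $r$ to the first $n-2$ components of $U_{x,r}$.

Cover the part of the exceptional set in $\bar B_3$ by finitely many small balls $B_{t_j}(x_j)$, with $t_1\ge t_2\ge\cdots$ and $\sum t_j^{n-2}\le\kappa$. Let $\chi_j$ be standard cut-off functions equal to $1$ on these balls. The function $\varphi\,(\max_{i\le j}\chi_i-\max_{i<j}\chi_i)$ is $C/t_j$-Lipschitz and supported in $B_{2t_j}(x_j)$. Summing over $j$ gives $|\mathcal G(\varphi\max_j\chi_j)|\le C\kappa$.

The remainder $\varphi\,(1-\max_j\chi_j)$ has compact support in the open set where (1.1) holds. Split it by a partition of unity at scale $r=r_j/100$ with bounded overlap. Apply (3.5) and Lemma 2.4 to each piece, sum, and let $j\to\infty$. This gives the bound $C(\nu(B_5)+\kappa)$, and (3.7) follows from Lemma 2.2.

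**Step 4: scale one.** Put $\mathcal E=\|k\|^2+\|k\|\,\Gamma_U(B_6)^{1/2}$ and
$$\rho_{ab}=\int(\varphi_aH_{abb}-\varphi_bH_{aab})\,dm.$$
The field $W$ is linear in $\nabla^2U$, with coefficients depending smoothly on $\nabla U$. On $\{|k|\le\frac14\}$ we freeze these coefficients at $M=I$. On the complement we use (3.4) and Lemma 2.3. The result is
$$\mathcal G(\varphi)=\rho_{n-1,n}-\frac12\sum_{a,b\le n-2}\rho_{ab}+O(\mathcal E).$$
By (3.1) and (3.2),
$$\rho_{ab}=\int\big(\tfrac12k^{aa}\varphi_{bb}+\tfrac12k^{bb}\varphi_{aa}-k^{ab}\varphi_{ab}\big)dm+O(\mathcal E).$$
So $\rho_{ab}$ is symmetric up to $O(\mathcal E)$. Also, (3.1) gives
$$\sum_b\rho_{ab}=-\frac12\int\langle\nabla\varphi,\nabla M^{aa}\rangle\,dm+O(\mathcal E)=\int\varphi\,d\Gamma^{aa}+O(\mathcal E+\kappa).$$
Therefore
$$\mathcal G(\varphi)=\frac12\sum_{a,b}\eta_a\rho_{ab}+O(\mathcal E)=\frac12\int\varphi\,d(\Gamma_U-2\Gamma_u)+O(\mathcal E+\kappa).$$
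Comparison with (3.7) finishes the proof. ∎

We now deduce that $\Gamma_U$ cannot concentrate in codimension two. Put
$$\Theta(x,r):=r^{2-n}\,\Gamma_{U_{x,r}}(B_{8r}(x))+\kappa r^2,\qquad\delta:=\Theta(p,1)=\Gamma_U(B_8)+\kappa.$$

**Proposition 3.3.** *For every $\beta>0$ there are $\theta\in(0,\frac1{10})$ and $\varepsilon>0$ such that every $\varepsilon$-chart at $(p,1)$ satisfies*
$$\theta^{-2}\int_{B_1}\Theta(x,\theta)^2\,dm(x)\le\beta\,\delta^2.$$

*Proof.* Take a sequence of $\varepsilon_i$-charts with $\varepsilon_i\to0$, so that $\delta_i\to0$. Along a subsequence, $\Gamma_i^{ab}/\delta_i$ converges to a positive semidefinite matrix of measures $\lambda$ on $B_4\subset\mathbb R^n$. Its trace $\lambda_0$ has mass at most $1$.

By the Poincaré inequality we may also assume that $k_i/\sqrt{\delta_i}\to h$ on $B_7$, strongly in $L^2$ and weakly in $W^{1,2}$. Since $|\mathbf\Delta k_i|(B_8)\le C\delta_i$, the limit $h$ is harmonic. Its derivatives on $B_5$ are thus bounded by dimensional constants.

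We claim that
$$\big|\operatorname{div}(2\lambda-\lambda_0I)\big|\le C\quad\text{on }B_4.\tag{3.8}$$
Let $\psi=\sum_c\varphi_{cc}$, and let $*$ denote contractions with constant coefficients. By (3.2) and (3.1),
$$\begin{aligned}\sum_b\int\big(\varphi_b\,d\mathbf\Delta M^{ab}-\tfrac12\varphi_a\,d\mathbf\Delta M^{bb}\big)&=\sum_b\int\big(k^{ab}\psi_b-\tfrac12k^{bb}\psi_a\big)+\int k*k*D^3\varphi\\&=-\sum_b\int\psi H_{abb}+\int k*k*D^3\varphi\\&=\int\psi\,H*k+\int k*k*D^3\varphi+O\Big(\int|\psi||k|^2|\nabla^2U|\Big).\end{aligned}$$
The last term is $o(\delta_i)$, because $k_i$ is bounded and the Sobolev inequality gives $\int|k_i|^4=o(\delta_i)$.

By (3.1), $H_i/\sqrt{\delta_i}$ converges weakly to a linear expression in $Dh$. After division by $\delta_i$, the right-hand side therefore tends to $\int\varphi F$, where $F$ is a quadratic expression in $h$ and its derivatives. The terms $\kappa M^{ab}m$ in $\Gamma^{ab}$ contribute only a constant matrix to $\lambda$. This proves (3.8).

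Next, apply Proposition 3.2 to the charts $OU_{x,r}$, with $O$ orthogonal and $x,r$ fixed. We have $T_{x,r}\to I$ and $\int_{B_{6r}(x)}|h-(h)_{B_r(x)}|^2\le Cr^{n+2}$. In the limit we obtain
$$\lambda_0(B_r(x))\le C\Big(\langle Q,\lambda\rangle(\bar B_{6r}(x))+r^n+r^{n/2}\lambda_0(\bar B_{6r}(x))^{1/2}\Big)\tag{3.9}$$
for all $x\in\bar B_2$, all $r\le\frac1{10}$ and all orthogonal projections $Q$ of rank $n-2$.

For fixed small $\theta$, Fubini's theorem gives
$$\limsup_i\ \delta_i^{-2}\theta^{-2}\int_{B_1}\Theta(x,\theta)^2\,dm\le C\theta^{2-n}\int_{\bar B_2}\lambda_0(\bar B_{16\theta}(x))\,d\lambda_0(x)+C\theta^2.$$
By Lemma 3.4 below, we can choose $\theta$, independently of the sequence, so that the right-hand side is less than $\beta$. The proposition follows by contradiction. ∎

*Proof of Theorem 3.1.* After rescaling, Lemma 2.4 provides an $\varepsilon$-chart $U$ at $(p,1)$, with $\varepsilon$ as small as we need.

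**Step 1: a trace inequality.** Apply Proposition 3.3 to the charts $U_{y,r}$ and integrate over $y$. If $\beta=\beta(n)$ is small, this gives
$$(\theta r)^{-2}\int_{B_R}\Theta(\cdot,\theta r)^2\le\tfrac14\,r^{-2}\int_{B_{R+r}}\Theta(\cdot,r)^2\qquad(R+r\le5).$$
With $t_j=\theta^j/10$ we obtain $\|\Theta(\cdot,t_j)\|_{L^2(B_4)}\le C2^{-j}t_j\delta$.

For Lipschitz $f$ and $x\in B_2$, the Poincaré inequality yields
$$|f(x)|\le C\|f\|_{L^1(B_5)}+C\sum_jt_j\,(|\nabla f|)_{B_{t_j}(x)}.$$
Integrate this against $\Gamma_U$ and use $\Gamma_U(B_t(y))\le Ct^{n-2}\Theta(y,t)$, which follows from (2.5). We get
$$\int_{B_2}|f|\,d\Gamma_U\le C\delta\,\|f\|_{W^{1,2}(B_5)}.\tag{3.10}$$
By density this holds for all $f\in W^{1,2}(B_5)$.

**Step 2: decay.** Taking $f=|k|$ in (3.10) gives $\Gamma_U(B_2\cap\{|k|>\frac14\})\le C\delta^{3/2}$. On $\{|k|\le\frac14\}$ we have $\Gamma_U\le C(|\nabla k|^2+\kappa)m$, by (3.1) and Lemma 2.5.

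Let $\bar k$ be the harmonic replacement of $k$ in $B_2$. Testing $\mathbf\Delta k$ with $k-\bar k$ and using (3.10) gives $\|\nabla(k-\bar k)\|_{L^2}\le C\delta$. The gradient estimate gives $|\nabla\bar k|^2\le C\delta$ on $B_1$. Altogether
$$\Gamma_U(B_{8s})\le C\big(s^n\delta+\delta^{3/2}\big)\qquad(s\le\tfrac1{10}).$$
Choosing first $s$ and then $\varepsilon$ small, we get $\Theta(p,s)\le s\,\Theta(p,1)$. This applies to every chart $U_{x,r}$. By iteration, $\Theta(x,r)\le\Psi r$ for $x\in B_4$.

**Step 3: the metric.** By the Poincaré inequality, $|T_{x,sr}T_{x,r}^{-1}-I|\le C\Theta(x,r)^{1/2}$, which is summable over scales. Hence $|T_{x,r}-I|\le\Psi$ and $\int_{B_r(x)}|\nabla M|^2\le\Psi r^{n-1}$. It follows that $\|M-I\|_{C^{1/2}(B_3)}\le\Psi$ and that $U$ is bi-Lipschitz on $B_3$.

Every blow-up of $U$ at $x$ is a harmonic map with constant Gram matrix $M(x)$. By the splitting theorem, it is an isometry onto $\mathbb R^n$ with the inner product $M(x)^{-1}$. So $d$ is locally the length distance of $g=M^{-1}$, and $m=\mathrm{vol}_g$.

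By (3.1) and Lemma 2.5, Bochner's formula becomes a diagonal elliptic system
$$\Delta_gM=F,\qquad|F|\le C(|\partial M|^2+\kappa).$$
Hölder continuous weak solutions of such a system are $C^{1,\alpha}$, with interior estimates [Gi, Ch. VI]. Then $F$ is bounded, and the Calderón–Zygmund estimates give the $W^{2,q}$ bounds. At this regularity $\mathbf{Ric}=\mathrm{Ric}_g\,m$, so $|\mathrm{Ric}_g|\le C\kappa$. ∎

**Lemma 3.4.** *Let $\mathcal M$ be the set of positive semidefinite matrix-valued measures $\lambda$ on $B_4\subset\mathbb R^n$ that have $\lambda_0(B_4)\le1$ and satisfy (3.8) and (3.9). Then*
$$\lim_{r\to0}\ \sup_{\lambda\in\mathcal M}\ r^{2-n}\int_{\bar B_2}\lambda_0(\bar B_r(x))\,d\lambda_0(x)=0.$$

*Proof.* Test (3.8) with radial vector fields centred at $x$. Writing $\lambda_{\rm rad}\ge0$ for the radial component of $\lambda$, we get
$$r\,\partial_r\lambda_0(B_r(x))-(n-2)\lambda_0(B_r(x))=2r\,\partial_r\lambda_{\rm rad}(B_r(x))+O(r^{n+1}).$$
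So $D(x,r):=r^{2-n}\lambda_0(\bar B_r(x))+Cr^3$ is nondecreasing in $r$ and bounded. Let $D(x)$ be its limit as $r\to0$.

Suppose that $D(x)>0$ at a $\lambda_0$-Lebesgue point $x\in\bar B_2$ of $d\lambda/d\lambda_0$. The value $A$ of this derivative at $x$ satisfies $A\ge0$ and $\operatorname{tr}A=1$. The measures $r^{2-n}\lambda(x+r\,\cdot)$ subconverge to $A\sigma$, where $\sigma(B_R)=D(x)R^{n-2}$ for all $R>0$.

By (3.8), $\sigma$ is invariant under translations in the range of $I-2A$. If this range had dimension at least $n-1$, we would have $\sigma(B_R)=O(R^{n-1})$ as $R\to0$, which is false. So $\frac12$ is a double eigenvalue of $A$, and $A$ vanishes on the complementary $(n-2)$-plane. Taking for $Q$ the projection onto this plane, (3.9) gives $D(x)=0$, a contradiction.

Thus $\int_{\bar B_2}D(x,r)\,d\lambda_0$ decreases to $0$ for every $\lambda\in\mathcal M$. This integral is upper semicontinuous in $\lambda$, and $\mathcal M$ is compact. By Dini's theorem the convergence is uniform. ∎

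## 4. Rigidity of cones and stability

For $X\in\mathcal C(\kappa)$ and $x\in X$, let $r_x$ be the supremum of all $r$ such that $B_s(x)$ is $\varepsilon_0$-flat for every $s\le r$. Theorem 3.1, volume convergence and the Bishop–Gromov inequality give the following.

- **(R1)** The set $X_{\rm reg}=\{r_x>0\}$ is open, and $r_y\ge cr_x$ for $y\in B_{cr_x}(x)$.
- **(R2)** Let $X_i\in\mathcal C(\kappa_i)$ converge without collapsing, with $\kappa_i$ bounded, and let $x_i\to x$. Then $x$ is regular if and only if $\liminf r_{x_i}>0$. In that case the metrics converge near $x$ in $C^{1,\alpha}$ and weakly in $W^{2,p}$.

Moreover,
$$\mathcal H^{n-2}(X_{\rm sing})=0.\tag{4.1}$$
To see this, let $F\subset X_{\rm sing}$ be compact and disjoint from the exceptional set. For small $r$, Theorem 3.1 gives $s_r\ge cr^{-2}$ on the $cr$-neighbourhood $B_{cr}(F)$. Since $m(F)=0$, condition (1.1) forces $r_j^{-2}m(B_{cr_j}(F))\to0$. Hence $\mathcal H^{n-2}(F)=0$.

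**Proposition 4.1.** *Let $X_i\in\mathcal C(\kappa_i)$ with $\kappa_i\to0$. Suppose that $(X_i,p_i)$ converges without collapsing to a product $\mathbb R^{n-2}\times Z$. Then every point of the limit is regular.*

*Proof.* We follow the scheme of [CN]. It suffices to treat the base point $p$. Choose harmonic maps $u_i:B_{10}(p_i)\to\mathbb R^{n-2}$ converging to the projection, and let $N_i\subset\mathbb R^{n-2}$ be the sets given by Lemma 4.2 below. Call a level set of $u_i$ *good* if its value lies neither in $N_i$ nor in $u_i(X_{i,\rm sing}\cap B_2(p_i))$. By (4.1), the measure of the excluded values tends to $0$.

We claim that, for some $c>0$ and all large $i$,
$$r_x\ge c\big(\tfrac32-d(x,p_i)\big)\quad\text{for all $x\in B_{3/2}(p_i)$ on good level sets}.$$
Suppose not. On a single good level set, the ratio $r_x/(\frac32-d(x,p_i))$ has a positive infimum, by (R1) and compactness. Choose good level sets along which this infimum tends to $0$, and points $x_i$ realizing it up to a factor $2$.

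Rescale so that $r_{x_i}=1$. By Lemma 4.2 the spaces subconverge to a product $\mathbb R^{n-2}\times Y$, and suitable affine transforms of the $u_i$ converge to the projection. The level sets subconverge to a nonempty closed set $L\subset\{0\}\times Y$.

By the choice of $x_i$ and (R2), all points of $L$ are regular. Near them the harmonic maps converge in $C^1$, so $L$ is open in $\{0\}\times Y$ by the implicit function theorem. Hence $L=\{0\}\times Y$.

The limit is therefore a Ricci-flat manifold, and $Y$ is a complete flat surface with quadratic volume growth. So $Y=\mathbb R^2$. Volume convergence now gives $r_{x_i}\to\infty$ in the rescaled spaces. This contradiction proves the claim.

Near a regular point of $\mathbb R^{n-2}\times Z$, the $u_i$ converge in $C^1$ to a submersion. So every regular point in $B_1(p)$ is a limit of points on good level sets. Regular points are dense, so the same holds for $p$. By the claim and (R2), $p$ is regular. ∎

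*Proof of Theorem 1.1.* Assume either condition, so that $X\in\mathcal C(\kappa)$ for some $\kappa$.

**Step 1: the regular set.** By Theorem 3.1, $X_{\rm reg}$ is open and is a $W^{2,p}_{\rm loc}$ Riemannian manifold with $\mathrm{Ric}_g\ge K$. By Lemma 2.1, $\mathrm{scal}_g\le\Lambda$ a.e. Together with (4.1), this proves condition 2 and (b).

**Step 2: the singular set.** By Proposition 4.1, a tangent cone that splits off $\mathbb R^{n-2}$ is Euclidean. Hence $\dim X_{\rm sing}\le n-3$.

Consider a tangent cone $\mathbb R^{n-3}\times C(Z)$. Away from $\mathbb R^{n-3}\times\{o\}$, its own tangent cones split off $\mathbb R^{n-2}$ and are limits of rescalings of $X$. So it is regular and Ricci-flat there, and $Z$ is the round $\mathbb S^2$ or $\mathbb{RP}^2$.

By (R2), relatively compact open subsets of the regular part embed into $X_{\rm reg}$. If $X_{\rm reg}$ is orientable, this excludes $\mathbb{RP}^2$. Thus (a) holds.

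**Step 3: convergence of $s_r$.** For $n=2$ there are no singular points, and (c) follows from Lemma 2.1. Let $n\ge3$ and fix a ball $B$. Constants may now depend on $X$ and $B$. Put $\varrho_x=\min(r_x,1)$.

There are $\beta\in(0,\frac12]$ and $c>0$ with the following property. If $x\in B$, $s\le1$, and $B_s(x)$ is $\beta s$-close to a ball centred at the tip of a cone $\mathbb R^{n-2}\times C(Z)$, then $r_x\ge cs$. Otherwise we would find examples with $\beta_i\to0$ and $r_{x_i}/s_i\to0$. Rescaling them by radii $t_i$ with $\beta_is_i+r_{x_i}\ll t_i\ll s_i$ would contradict Proposition 4.1 and (R2).

By the quantitative stratification theorem [ABS], the points $x\in B$ for which no such ball exists with $s\in[r,1]$ form a set of measure at most $Cr^{3-\beta}$. Hence
$$m\big(B\cap\{\varrho_x<r\}\big)\le Cr^{5/2},\qquad\text{so}\qquad\varrho^{-2}\in L^1_{\rm loc}(X).$$

By Theorem 3.1 and Lemma 2.1, the mean of $\sup_{r\le1}|s_r|$ over $B_{c\varrho_x}(x)$ is at most $C\varrho_x^{-2}$. By (R1), $\varrho$ is comparable to $\varrho_x$ on this ball. Vitali's lemma now gives $\sup_{r\le1}|s_r|\in L^1_{\rm loc}(X)$. Dominated convergence yields (c), and (c) implies condition 1. ∎

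*Proof of Theorem 1.2.* The limit $X$ is a non-collapsed RCD$(K,n)$ space. By (R1) and (R2), $X_{\rm reg}$ is open and the metrics converge there as stated. Curvature is linear in the second derivatives of the metric, so the curvature bounds pass to the limit.

Tangent cones of $X$ are limits of rescalings of the $X_i$. By Proposition 4.1, $\dim X_{\rm sing}\le n-3$. Thus $X$ satisfies condition 2 of Theorem 1.1, and hence condition 1. ∎

*Proof of Corollary 1.3.* We have
$$s_r-nK=\frac{6(n+2)}{\omega_nr^{n+2}}\big(v_K(r)-m(B_r(\cdot))\big)+O(r^2),$$
and the first term on the right is nonnegative. So conditions 1 and 2 are equivalent. Their equivalence with 3 follows from Theorem 1.1, since Einstein metrics are analytic in harmonic coordinates. ∎

*Proof of Corollary 1.4.* The cone is a non-collapsed RCD$(0,n)$ space [Ke, DG].

If $Z$ is Einstein, the cone is smooth and Ricci-flat outside a closed set of dimension at most $n-3$. So $\mathrm{scal}\le0$ by Theorem 1.1.

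Conversely, if $\mathrm{scal}\le\Lambda$, scale invariance and Theorem 1.1 show that the regular part of the cone is smooth and Ricci-flat. The squared distance from the tip has constant Laplacian, so it is smooth there. Hence $Z$ is a smooth manifold with $\mathrm{Ric}=n-2$ outside a closed set of dimension at most $n-4$. Theorem 1.1 applied to $Z$ finishes the proof. ∎

It remains to prove the slicing theorem of [CN] in the synthetic setting.

**Lemma 4.2.** *In the situation of Proposition 4.1, there are sets $N_i\subset\mathbb R^{n-2}$ of measure tending to $0$ with the following property. Let $x_i\in B_2(p_i)$ with $u_i(x_i)\notin N_i$, and let $t_i\to0$. Then $(X_i,t_i^{-1}d,x_i)$ subconverges to a product $\mathbb R^{n-2}\times Y$, and suitable invertible affine transforms of the $u_i$ converge to the projection.*

*Proof.* We may assume $n\ge3$. Constants may depend on the lower volume bound. Put $J_l=|du_i^1\wedge\dots\wedge du_i^l|$. By Lemma 2.2 there are $\beta_i\to0$ with $\sum_l|\mathbf\Delta J_l|(B_5)\le\beta_i^2$. Consider the condition
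$$s^2\,|\mathbf\Delta J_l|(B_s(x))\le\beta_i\int_{B_s(x)}J_l\,dm\qquad(l=1,\dots,n-2).\tag{4.2}$$

**Step 1.** Suppose that (4.2) holds at $x_i$ for all $s\in[t_i,1]$. We show that the stated conclusion holds.

Let $T_s$ be the lower triangular matrix with positive diagonal for which the Gram matrix $M_s$ of $T_su_i$ has mean $I$ on $B_s(x_i)$. Put $E_i(s)=(|M_s-I|)_{B_s(x_i)}$. Fix a small $\tau=\tau(n)$, and let $s_i\ge t_i$ be minimal such that $E_i\le\tau$ on $[s_i,1]$. On this interval, $T_{s/2}$ is well defined and $|T_{s/2}T_s^{-1}-I|\le C\tau$. Since $u_i$ converges to a projection, $s_i\to0$.

Rescale by $s_i$. The maps $T_{s_i}u_i$, suitably translated, subconverge to an entire harmonic map $w$ on an RCD$(0,n)$ space. If $\tau$ is small, $|\nabla w|\le CR^{1/2n}$ on balls of radius $R\ge1$.

A triangular transformation multiplies each $J_l$ by a constant. So (4.2) shows that the functions $|dw^1\wedge\dots\wedge dw^l|$ are harmonic. They grow sublinearly and are therefore constant.

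In particular $|\nabla w^1|=1$, so $w^1$ splits off a line. The function $\langle\nabla w^1,\nabla w^2\rangle$ is then harmonic and sublinear, hence constant, and it vanishes by the normalization. So $|\nabla w^2|=|dw^1\wedge dw^2|$ is constant. Continuing in this way, $w$ is the projection onto a factor $\mathbb R^{n-2}$.

Thus $E_i(s_i)\to0$. By minimality, $s_i=t_i$ for large $i$.

**Step 2.** Let $A_i$ be the set of $x\in B_2(p_i)$ at which (4.2) fails for some $s\le1$, and let $N_i=u_i(A_i)$. For $x\in A_i$, choose a radius $s$ at which (4.2) fails and which exceeds half the supremum of all such radii. These radii tend to $0$ uniformly as $i\to\infty$.

By Step 1, for large $i$ we have $E_i\le\tau$ on $[2s,1]$, at every such $x$. So $|\nabla T_{2s}u_i|\le C$ on $B_{5s}(x)$, and $J_{n-2}\det T_{2s}\ge\frac12$ on at least half of $B_s(x)$. For an index $l$ violating (4.2) we obtain
$$\mathcal L^{n-2}\big(u_i(B_{5s}(x))\big)\le\frac{Cs^{n-2}}{\det T_{2s}}\le\frac C{s^2}\int_{B_s(x)}J_{n-2}\le\frac C{s^2}\int_{B_s(x)}J_l\le\frac C{\beta_i}|\mathbf\Delta J_l|(B_s(x)).$$
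Vitali's lemma gives $\mathcal L^{n-2}(N_i)\le C\beta_i$. ∎

**Example 4.3.**

1. The cone over $\mathbb S^2(1/\sqrt3)\times\mathbb S^2(1/\sqrt3)$ has infinite Ricci curvature at its tip in the sense of [ES]. In the present sense it is Einstein with constant $0$.
2. The flat orbifolds $\mathbb T^3/\pm$ and $\mathbb T^4/\pm$ are Einstein. So both dimension bounds in Theorem 1.1 are sharp.
3. On $\mathbb T^2/\pm$, the integral in Corollary 1.3 with $K=0$ has exact order $r^{n+2}$. So the vanishing of the limit cannot be weakened to its finiteness.
4. Quotients of $\mathbb R^3$ by screw motions are flat and can collapse to a non-flat surface. So the Einstein equation does not pass to collapsed limits. We make no claim about collapsed or weighted spaces.
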